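\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\p}{\partial}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\ECH}{\operatorname{ECH}}
\newcommand{\HM}{\widehat{HM}{}}
\newcommand{\PD}{\operatorname{PD}}
\newcommand{\std}{{\operatorname{std}}}
\numberwithin{equation}{section}

\title{Homology Spheres of Contact Type in $\RR^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We answer the question whether $S^3$ is the only rational homology sphere
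that embeds in standard symplectic $\RR^4$ as a hypersurface of contact type.
It is not: infinitely many hyperbolic integral homology spheres do so, and they
bound contractible Weinstein domains. On the other hand, no rational homology
sphere with nontrivial first homology does. More generally, a domain in
$\RR^4$ with connected contact type boundary and $b_1=0$ is acyclic. The
obstruction, like that of Latschev and Wendl, tracks the unit of a holomorphic
curve theory through an exact cobordism. The construction works in any
symplectization, and shows that every contact $3$-manifold is exactly
cobordant in both directions to hyperbolic ones.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

A closed hypersurface in $(\RR^4,\omega_\std)$ is of \emph{contact type} if it
is transverse to a Liouville vector field defined near it. Star-shaped
hypersurfaces are examples, as are the boundaries of suitable neighborhoods of
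isotropic circles and of smooth or mildly singular Lagrangian surfaces
\cite{NS}. In higher dimensions, $h$-principles supply a large stock of further
examples \cite{CE15}, but in dimension four little is known about which
$3$-manifolds occur. Mark and Tosun \cite{MT} proved that no nontrivial Brieskorn
homology sphere does, and observed that the ball is the only strictly
pseudoconvex, polynomially convex domain in $\CC^2$ bounded by a rational
homology sphere. This leaves a basic question open:
\begin{center}
\emph{Is $S^3$ the only rational homology sphere of contact type in $\RR^4$?}
\end{center}
We show that the answer is yes at the level of integral homology, and no at the
level of manifolds.

The question is really one about cobordisms. An \emph{exact cobordism from
$(Y_-,\xi_-)$ to $(Y_+,\xi_+)$} is a compact symplectic manifold $(Z,d\lambda)$
with $\p Z=Y_+\sqcup(-Y_-)$ on which $\lambda$ restricts to positive contact
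forms for $\xi_\pm$. The region between a contact type rational homology sphere
and a large round sphere is such a cobordism. In \cite{LW}, Latschev and Wendl
obstruct exact cobordisms by exploiting one simple fact. Every holomorphic curve
in an exact cobordism has a positive end, so the induced map on Symplectic Field
Theory fixes the unit. They compare this with the action of a formal variable
$\hbar$, which yields the \emph{order of algebraic torsion}, and they refine the
comparison by recording the homology classes of curves.

We use the analogous fact about the unit in Embedded Contact Homology
(ECH). For smooth reasons, a rational homology cobordism to $S^3$
carries the entire $U$-tower injectively in \emph{every} spin$^c$ structure.
Exactness lets the unit survive in only one. This leads to our first result,
proved in \S\ref{sec:ECH}.

\begin{thm}
\label{thm:acyclic}
Let $Y\subset(\RR^4,\omega_\std)$ be a closed connected hypersurface of contact
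type, and let $W$ be the compact domain that it bounds. If $b_1(W)=0$, then $W$
has the integral homology of a point. In particular, every rational homology
sphere of contact type in $\RR^4$ is an integral homology sphere.
\end{thm}

By the Duval--Sibony criterion, a compact, strictly pseudoconvex, rationally
convex domain in $\CC^2$ is diffeomorphic to a domain in $(\RR^4,\omega_\std)$
with connected contact type boundary, see \cites{CE15,MT}. We therefore obtain:

\begin{cor}
\label{cor:rational}
A compact, strictly pseudoconvex, rationally convex domain in $\CC^2$ with
$b_1=0$ is acyclic. If it is simply connected, it is contractible.
\end{cor}

\begin{remark}
A neighborhood of a Lagrangian torus shows that the hypothesis on $b_1$ is
needed. Pseudoconvexity alone is not enough either, since Gompf \cite{Gompf}
found Stein domains in $\CC^2$ that are homotopy equivalent to $S^2$. One case
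of Corollary~\ref{cor:rational}, a disk bundle over $\RR P^2$, is due to
Nemirovski and Siegel \cite{NS}, who used the nonexistence of Lagrangian Klein
bottles. The idea of studying a contact type hypersurface through the Floer
theory of its exterior is due to Mark and Tosun \cite{MT}.
\end{remark}

Our second result shows that ``acyclic'' cannot be improved to ``a ball''. If
$K\subset S^1\times S^2$ is a knot that generates the fundamental group and $f$
is a framing of $K$, let $W(K,f)$ denote the result of attaching a $2$-handle to
$S^1\times B^3$ along $(K,f)$. These are the contractible manifolds of
\emph{Mazur type}.

\begin{thm}
\label{thm:Mazur}
For every such knot $K$ and all sufficiently negative framings $f$, the manifold
$W(K,f)$ has a Weinstein structure that embeds symplectically into
$(\RR^4,\omega_\std)$. In particular, infinitely many pairwise non-homeomorphic
hyperbolic integral homology spheres are of contact type in $\RR^4$.
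\end{thm}

To our knowledge, these are the first examples of contact type rational homology
spheres in $\RR^4$ other than $S^3$. The construction is not special to $S^3$:

\begin{thm}
\label{thm:general}
Let $(M,\xi)$ be a closed connected contact $3$-manifold. There are infinitely
many pairwise non-homeomorphic closed hyperbolic manifolds $M'$ with a contact
structure $\xi'$ such that:
\begin{enumerate}
\item $(M',\xi')$ is a contact type hypersurface in the symplectization of
$(M,\xi)$;
\item there are a Weinstein cobordism from $(M,\xi)$ to $(M',\xi')$ and an exact
cobordism from $(M',\xi')$ to $(M,\xi)$, both of which are integral homology
cobordisms.
\end{enumerate}
\end{thm}

Thus an invariant that is monotone under exact cobordisms, such as those of
\cites{LW,MZ}, takes all of its $3$-dimensional values on hyperbolic manifolds.
The examples of \cite{LW} are products $S^1\times\Sigma$, and their higher
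dimensional counterparts were recently constructed by Zhou \cite{Zhou}. We can
now move the $3$-dimensional hierarchy to manifolds without essential tori.

\begin{cor}
\label{cor:hierarchy}
There are closed hyperbolic contact $3$-manifolds $(M_k,\xi_k)$, $k\ge1$, such
that $(M_k,\xi_k)$ has algebraic torsion of order $k$ but not $k-1$. There is no
exact cobordism from $(M_\ell,\xi_\ell)$ to $(M_k,\xi_k)$ when $\ell>k$.
\end{cor}

\begin{remark}
The first sentence of Corollary~\ref{cor:hierarchy} inherits from \cite{LW} a
dependence on the analytical foundations of Symplectic Field Theory. Nothing
else in this paper does.
\end{remark}

\begin{remark}
\label{remark:credit}
The proofs of Theorems~\ref{thm:Mazur} and~\ref{thm:general} are constructive
and make no use of the invariants of \cite{LW}. They have two known ingredients.
The first is the ``light bulb'' theorem for concordance \cites{DNPR,Yildiz}. The
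second is the theorem of Dimitroglou Rizell \cite{DR} that totally real
concordances can be approximated by Lagrangian ones after stabilizing the ends,
which has a precursor in the Lagrangian caps of Lin \cite{Lin}. We include
proofs of the versions that we need. What is new is the observation that the
stabilizations at the positive end do no harm when that end cancels a
$1$-handle, so that the two results together reverse a Legendrian surgery.
\end{remark}

\begin{remark}
\label{remark:notStein}
Let $Y=\p W$ be one of the hyperbolic examples in Theorem~\ref{thm:Mazur}. Then
$Y$ has an exact cobordism to $(S^3,\xi_\std)$ but no Stein cobordism $Z$ to it.
Indeed, $W\cup Z$ would be a Stein filling of $S^3$, hence a ball, so $Z$ would
be a homology cobordism built on $Y$ from $1$- and $2$-handles. By Gordon's
argument, see \cite{DLVW}, $\pi_1(Y)$ would inject into $\pi_1(Z)$, which is a
quotient of $\pi_1(S^3)$. This explains why the examples cannot be obtained as
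Weinstein subdomains of the ball with Weinstein complement.
\end{remark}

The paper is organized as follows. In \S\ref{sec:ECH} we recall the relevant
properties of cobordism maps and prove Theorem~\ref{thm:acyclic}. The Lagrangian
concordances are constructed in \S\ref{sec:concordance}, and in
\S\ref{sec:examples} we use them to prove Theorems~\ref{thm:Mazur}
and~\ref{thm:general} and Corollary~\ref{cor:hierarchy}. Some remaining questions
are collected in \S\ref{sec:outlook}.

\section{The unit in ECH as an obstruction}
\label{sec:ECH}

\subsection{Review of cobordism maps}

All $3$-manifolds in this section are closed, connected and oriented, and all
cobordisms are connected. Floer groups have coefficients in $\ZZ/2$. Singular
homology has coefficients in $\ZZ$ unless indicated otherwise.

The monopole Floer cohomology of $Y$ is a direct sum
$\HM^*(Y)=\bigoplus_\fs\HM^*(Y,\fs)$ over spin$^c$ structures \cite{KM}. A
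cobordism $Z$ from $Y_-$ to $Y_+$ with a spin$^c$ structure $\fs$ induces a map
$$
\Phi_{Z,\fs}:\HM^*(Y_+,\fs|_{Y_+})\to\HM^*(Y_-,\fs|_{Y_-}),
$$
and we write $\Phi_Z=\sum_\fs\Phi_{Z,\fs}$. In our applications this sum is
finite. We use four published facts.

\begin{enumerate}
\item[(F1)] For a contact structure $\xi$ on $Y$ and $\Gamma\in H_1(Y)$, there
is a canonical isomorphism
$\ECH(Y,\xi,\Gamma)\cong\HM^{-*}(Y,\fs_\xi+\PD(\Gamma))$ \cite{Taubes}. The empty
orbit set defines a class $[\emptyset]$, the \emph{unit}, which lies in the
single summand with $\Gamma=0$. It is nonzero for $(S^3,\xi_\std)$.

\item[(F2)] If $Z$ is an exact cobordism, then
$\Phi_Z[\emptyset]=[\emptyset]$. This follows from the direct limit and
holomorphic curve axioms of \cite[Theorem~1.9]{HT}, because a nonempty
holomorphic curve in the completion of $Z$ must have a positive end.

\item[(F3)] If $Z_1$ and $Z_2$ are glued along a rational homology sphere, then
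spin$^c$ structures $\fs_1,\fs_2$ that agree there glue uniquely, and the map
induced by the result is $\Phi_{Z_1,\fs_1}\circ\Phi_{Z_2,\fs_2}$
\cite[\S26]{KM}.

\item[(F4)] If $D$ is a cobordism from $S^3$ to $S^3$ with $b_1(D)=b_2(D)=0$,
then $\Phi_{D,\fs}$ is an isomorphism for every $\fs$.
\end{enumerate}

To see how (F4) follows from the literature, note that such a cobordism induces
an isomorphism of degree zero on $\overline{HM}_*(S^3)\cong(\ZZ/2)[U,U^{-1}]$,
see \cite[Proposition~39.1.2]{KM} and \cite[\S2]{KMOS}. The group $\HM_*(S^3)$
embeds naturally in this as the part below a fixed degree, so the map on
$\HM_*(S^3)$ is an isomorphism too. Dualizing gives (F4).

\begin{lemma}
\label{lemma:injective}
Let $Z$ be a cobordism from $Y$ to $S^3$ with $b_1(Z)=b_2(Z)=0$. Then $Y$ is a
rational homology sphere, and $\Phi_{Z,\fs}$ is injective for every spin$^c$
structure $\fs$ on $Z$.
\end{lemma}

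\begin{proof}
Capping off $S^3$ with a ball gives a manifold with connected boundary and
$b_1=b_2=0$. This is a rational homology ball, so $Y$ is a rational homology
sphere. Let $Z'$ be $Z$ with the opposite orientation, regarded as a cobordism
from $S^3$ to $Y$, and let $\fs'$ be the spin$^c$ structure on $Z'$ corresponding
to $\fs$. The double $D=Z'\cup_YZ$ has $b_1=b_2=0$. By (F3) and (F4), the
composition $\Phi_{Z',\fs'}\circ\Phi_{Z,\fs}$ is an isomorphism.
\end{proof}

\subsection{Consequences for exact cobordisms to the sphere}

\begin{prop}
\label{prop:exterior}
Let $Z$ be an exact cobordism from $(Y,\xi)$ to $(S^3,\xi_\std)$ such that
$b_2(Z)=0$ and $H_1(Y)\to H_1(Z)$ is surjective. Then $H_1(Z)=0$.
\end{prop}

\begin{proof}
Assume first that $b_1(Z)=0$. Then $H_2(Z,Y)$ is finite by
Lemma~\ref{lemma:injective}, and $H_1(Z,Y)=0$ by hypothesis. Hence $H^2(Z,Y)=0$,
so $H^2(Z)\to H^2(Y)$ is injective. Distinct spin$^c$ structures on $Z$
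therefore have distinct restrictions to $Y$. By (F2),
$$
[\emptyset]=\sum_\fs\Phi_{Z,\fs}[\emptyset]\in\HM^*(Y).
$$
The terms on the right lie in distinct summands, and each is nonzero by
Lemma~\ref{lemma:injective}. The left hand side lies in a single summand. Thus
$Z$ has only one spin$^c$ structure, which means $H^2(Z)=0$. Since $H_1(Z)$ is
finite and isomorphic to the torsion subgroup of $H^2(Z)$, it vanishes.

Now suppose $r=b_1(Z)>0$, and write
$H_1(Z)=\ZZ e_1\oplus\dots\oplus\ZZ e_r\oplus T$ with $T$ finite. We derive a
contradiction by converting the free part into torsion. By surjectivity, there
is a Legendrian link $L_1\cup\dots\cup L_r\subset Y$ with $[L_i]=2e_i$ in
$H_1(Z)$. Let $(Y_0,\xi_0)$ be the result of contact $(+1)$-surgery on this
link. By the cancellation lemma of Ding and Geiges \cite{DG}, there is a
Weinstein cobordism $C$ from $(Y_0,\xi_0)$ to $(Y,\xi)$ that consists of $r$
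two-handles. Viewed from $Y$, these handles are attached along the $L_i$.

After rescaling and inserting a piece of the symplectization, $Z_0=C\cup_YZ$ is
an exact cobordism from $(Y_0,\xi_0)$ to $(S^3,\xi_\std)$. The classes $2e_i$ are
rationally independent, so
$$
b_2(Z_0)=0,\qquad H_1(Z_0)\cong(\ZZ/2)^r\oplus T.
$$
The map $H_1(Y_0)\to H_1(C)$ is onto because $C$ consists of $2$-handles. The map
$H_1(C)\to H_1(Z_0)$ is onto because $H_1(Y)\to H_1(Z)\to H_1(Z_0)$ is. The first
case thus applies to $Z_0$ and gives $H_1(Z_0)=0$, which is false.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:acyclic}]
Let $B\subset\RR^4$ be a round ball containing $W$ in its interior, and put
$Z=\overline{B\setminus W}$. Alexander duality and the Mayer--Vietoris sequence
give
$$
H_2(Z)\cong H^1(W)=0,\qquad H_1(Z)\cong H^2(W),\qquad
H_1(Y)\cong H_1(W)\oplus H_1(Z).
$$
In particular $H_1(Y)\to H_1(Z)$ is onto, and $H^1(Z;\RR)\to H^1(Y;\RR)$ is an
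isomorphism since $b_1(W)=0$.

We claim that $Z$ is an exact cobordism. Let $\lambda_Y$ be a primitive of
$\omega_\std$ near $Y$ that restricts to a contact form. The difference
$\lambda_Y-\lambda_\std$ is closed, so Stokes' theorem gives
$\int_{\p W}\lambda_Y\wedge d\lambda_Y=\int_W\omega_\std^2>0$. As $Y$ is
connected, $\lambda_Y$ is a positive contact form on $\p W$. Since
$H^1(Z;\RR)\to H^1(Y;\RR)$ is onto and $H^1(\p B;\RR)=0$, there is a closed
$1$-form $\kappa$ on $Z$ that equals $\lambda_Y-\lambda_\std$ near $Y$ and
vanishes near $\p B$. The primitive $\lambda_\std+\kappa$ proves the claim.

Proposition~\ref{prop:exterior} now gives $H^2(W)\cong H_1(Z)=0$. We also have
$H^1(W)=0$, and $H^3(W)=0$ because the complement of $W$ is connected. Hence $W$
is acyclic and $Y$ is an integral homology sphere. Finally, if $Y$ is a rational
homology sphere, then $b_1(W)\le b_1(Y)=0$, so the hypothesis holds.
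\end{proof}

\section{Lagrangian concordances between stabilized knots}
\label{sec:concordance}

Let $(Y,\xi=\ker\alpha)$ be a closed contact $3$-manifold. We write its
symplectization as $SY=(0,\infty)\times Y$, with Liouville form $\lambda=q\alpha$
and $\omega=d\lambda$. Knots are oriented. A \emph{concordance} from $K_-$ to
$K_+$ is a properly embedded annulus in $SY$ that agrees with the cylinder over
$K_-$ for small $q$ and with the cylinder over $K_+$ for large $q$. For a
Legendrian knot $\Lambda$, we denote by $\Lambda^{a,b}$ the result of $a$
positive and $b$ negative stabilizations, which is well defined up to Legendrian
isotopy.

This section proves the following form of the result of \cite{DR}.

\begin{prop}
\label{prop:Lagrangian}
Suppose there is a smooth concordance between Legendrian knots $\Lambda_-$ and
$\Lambda_+$. Then there is an integer $n$ such that for all $a,b\ge n$, there is
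a Lagrangian concordance from $\Lambda_-^{a,b}$ to a stabilization of
$\Lambda_+$.
\end{prop}

\subsection{Reduction to a model}

Fix an $\omega$-compatible almost complex structure $J$ on $SY$ that is invariant
under dilation of $q$, preserves $\xi$, and maps $q\p_q$ to the Reeb vector
field. Cylinders over Legendrian knots are Lagrangian, hence totally real.

\begin{lemma}
\label{lemma:totallyReal}
Some stabilizations of $\Lambda_-$ and $\Lambda_+$ are joined by a totally real
concordance.
\end{lemma}

\begin{proof}
Let $A$ be a smooth concordance. Let $e$ be the Euler number of its normal bundle
relative to the contact framings at the two ends. Let $c$ be the first Chern
number of $T(SY)|_A$ relative to the complex framings $(\p_q,\dot\Lambda_\pm)$.
By Lai's formulas \cite{Lai}, the algebraic numbers of positive and of negative
complex points of $A$ are $(e\pm c)/2$, up to sign conventions. In particular
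$e\equiv c$ modulo $2$.

A stabilization of $\Lambda_\pm$ is smoothly isotopic to $\Lambda_\pm$ by an
isotopy supported in a small ball, and we can extend $A$ by the trace of this
isotopy. The contact framing drops by one, so $e$ changes by $\pm1$, with the
sign determined by which end is stabilized. The rotation number, and hence $c$,
also changes by $\pm1$, and at each end both signs can be realized. All four
changes $(\pm1,\pm1)$ are thus available, and we can arrange $e=c=0$.

Both algebraic counts of complex points then vanish. By the cancellation theorem
of Eliashberg and Harlamov, $A$ is isotopic by a compactly supported isotopy to a
totally real annulus; see \cite{Forstneric}, and \cite[\S19.4]{EM} for the
underlying $h$-principle of Gromov, which does not require $J$ to be integrable.
\end{proof}

Let $S^1=\RR/\ZZ$ and $Q=S^1\times(0,\infty)$. We give $T^*Q$ the coordinates
$(\theta,q,y,t)$ and the symplectic form $\omega_Q=-d(y\,d\theta+t\,dq)$. A
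Legendrian knot in $(Y,\alpha)$ has a neighborhood strictly contactomorphic to
$\{|p|,|z|<\delta\}$ in $(J^1S^1,dz-p\,d\theta)$. The substitution
\begin{equation}
\label{eqn:substitution}
y=qp,\qquad t=z
\end{equation}
turns $q(dz-p\,d\theta)$ into $d(qt)-(y\,d\theta+t\,dq)$. The knots $\Lambda_\pm$
therefore determine symplectic embeddings
$$
\Psi_\pm:\{|y|<\delta q,\ |t|<\delta\}\to SY
$$
that take the zero section to the cylinders over $\Lambda_\pm$.

\begin{lemma}
\label{lemma:model}
Suppose $\Lambda_-$ and $\Lambda_+$ are joined by a totally real concordance $A$.
Then there are a compactly supported function $g:Q\to\RR$, a number
$\epsilon>0$, and a symplectic embedding
$$
\Psi:\mathcal U=\{|y-g(\theta,q)|<\epsilon q,\ |t|<\epsilon\}\to SY
$$
that agrees with $\Psi_-$ for small $q$ and with $\Psi_+$ for large $q$.
\end{lemma}

\begin{proof}
Parametrize $A$ by a map $\iota:Q\to SY$ that agrees with $\Psi_\pm$ on the zero
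section near the two ends. The $1$-form $\beta=-\iota^*\lambda$ has compact
support, and $\omega_Q$ restricts on its graph to $-d\beta=\iota^*\omega$.

We first find a Lagrangian subbundle $F\subset T(SY)|_A$ complementary to $TA$.
Let $v=\p_q\iota$, and let $w$ be the component of $\p_\theta\iota$ orthogonal to
the complex line through $v$. Since $A$ is totally real, $w\ne0$. Put
$F=\operatorname{span}(Jv,Jw)$. This plane is Lagrangian because $Jv$ and $Jw$
lie in orthogonal complex lines, and $TA+F$ contains the basis $v,Jv,w,Jw$. Near
the ends $TA$ is Lagrangian, so its Lagrangian complements form an affine space.
We may therefore modify $F$ there so that it eventually agrees with the image of
the cotangent fibers under $\Psi_\pm$.

The form $\omega$ identifies $F$ with $T^*Q$. Together with $d\iota$, this gives
a symplectic bundle isomorphism from $T(T^*Q)$ along the graph of $\beta$ to
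$T(SY)|_A$. By the relative symplectic neighborhood theorem, it is induced by a
symplectic embedding $\Psi'$ of a neighborhood $\mathcal U'$ of the graph, equal
to $\Psi_\pm$ near the ends. After shrinking $\delta$, there is a number $q_1$
such that over $\{q\le1/q_1\}\cup\{q\ge q_1\}$ the form $\beta$ vanishes and
$\mathcal U'$ contains $\{|y|<\delta q,\ |t|<\delta\}$.

It remains to remove the $dq$-component of $\beta$. Set
$h(\theta)=\int_0^\infty\beta(\p_q)\,dq$. Choose a compactly supported function
$\rho$ on $(q_1,\infty)$ with integral $1$ and $|\rho|\max|h|<\delta/2$. The
graph of $\beta'=\beta-\rho(q)h(\theta)\,dq$ still lies in $\mathcal U'$, and the
function
$$
G(\theta,q)=\int_0^q\beta'(\p_q)\,dq
$$
has compact support. Hence $\beta'=dG+g\,d\theta$ for a compactly supported
function $g$. Fiberwise translation by $dG$ is a symplectomorphism $\tau$ of
$T^*Q$. It is the identity near both ends and takes the graph of $g\,d\theta$ to
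the graph of $\beta'$. For small $\epsilon$ we have
$\tau(\mathcal U)\subset\mathcal U'$, and we set $\Psi=\Psi'\circ\tau$.
\end{proof}

\subsection{Lagrangian annuli in the model}

The graph of $g\,d\theta$ fails to be Lagrangian because $g$ depends on $q$. We
compensate by inserting many small loops whose areas grow with $q$. The growth is
what keeps the surface embedded.

\begin{lemma}
\label{lemma:loops}
Let $g$ and $\mathcal U$ be as in Lemma~\ref{lemma:model}. There is an integer
$n$ such that for all $a,b\ge n$, the set $\mathcal U$ contains a properly
embedded Lagrangian annulus with the following property. Near both ends it
corresponds under \eqref{eqn:substitution} to the cylinder over a Legendrian knot
in $J^1S^1$ obtained from the zero section by $a$ positive and $b$ negative
stabilizations.
\end{lemma}

\begin{proof}
Choose $C>0$ with $|\p_qg|\le C$. Since $g$ vanishes for small $q$, we also have
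$|g|\le Cq$. Fix a smooth convex closed curve $O\subset(0,\tfrac12)\times[0,H]$,
for some $H>0$, that encloses area $1$, meets the horizontal axis in a segment,
and has exactly two vertical tangents, both at points of nonzero curvature.

Let $N$ and $k$ be large integers, to be specified below. Divide $S^1$ into the
intervals $I_j=[j/N,(j+1)/N]$, and choose arbitrary integers $k_j^\pm\ge k$. Let
$g_j(q)$ be the average of $g(\cdot,q)$ over $I_j$, and set
$$
w_j^\pm(q)=Cq\pm\tfrac12g_j(q).
$$
These functions satisfy
\begin{equation}
\label{eqn:weights}
0<w_j^\pm\le\tfrac32Cq,\qquad \tfrac12C\le\p_qw_j^\pm\le\tfrac32C,\qquad
w_j^+-w_j^-=g_j.
\end{equation}
In the cylinder with coordinates $(\theta,\eta)$, define the ovals
\begin{align*}
O_j^+(q)&=\Big\{\Big(\tfrac{j+x_1}{N},\ \tfrac{w_j^+(q)}{k_j^+}\,x_2\Big)
\ \Big|\ (x_1,x_2)\in O\Big\},\\
O_j^-(q)&=\Big\{\Big(\tfrac{j+1/2+x_1}{N},\ -\tfrac{w_j^-(q)}{k_j^-}\,x_2\Big)
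\ \Big|\ (x_1,x_2)\in O\Big\}.
\end{align*}
They are pairwise disjoint, and $O_j^\pm(q)$ encloses area $w_j^\pm/(Nk_j^\pm)$.

Consider the smooth closed immersed curve that travels once along the axis
$\{\eta=0\}$ in the positive direction, with the following detours. On reaching
the middle of the straight segment of $O_j^+$, it makes $k_j^+$ counterclockwise
turns around that oval. On reaching the middle of the straight segment of
$O_j^-$, it makes $k_j^-$ clockwise turns around that one. The ovals depend on
$q$ only through vertical scaling, so we can parametrize this curve as
$u\mapsto(\theta(u),\eta(u,q))$, $u\in S^1$, with $\theta$ independent of $q$ and
$\theta(0)=0$. Put
$$
y(u,q)=g(\theta(u),q)+\eta(u,q),\qquad
f(u,q)=\int_0^uy(u',q)\,\theta'(u')\,du'.
$$

For fixed $q$, the integral of $y\,d\theta$ over one turn around $O_j^\pm$ equals
\begin{equation}
\label{eqn:turn}
\mp\frac{w_j^\pm(q)}{Nk_j^\pm},
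\end{equation}
because $g\,d\theta$ integrates to zero over a closed loop above an interval. The
integral over the whole part of the curve above $I_j$ is therefore
$(g_j-w_j^++w_j^-)/N=0$. So $f$ vanishes at the endpoints of every $I_j$, and is
in particular a well defined function on $S^1\times(0,\infty)$. We define
$$
L(u,q)=\big(\theta(u),\,q,\,y(u,q),\,\p_qf(u,q)\big)\in T^*Q.
$$
This is a proper immersion, and it is Lagrangian because
$L^*(y\,d\theta+t\,dq)=df$.

\emph{The map $L$ is injective.} Suppose $u\ne u'$ give the same values of
$\theta$ and $y$ at some $q$. Then they give the same value of $\eta$, so they
lie on one oval and differ by $m\ne0$ complete turns. This persists for all $q$.
Hence $f(u',q)-f(u,q)$ is $m$ times \eqref{eqn:turn}, and its $q$-derivative is
nonzero by \eqref{eqn:weights}. The $t$-coordinates of the two points are
therefore different.

\emph{The image lies in $\mathcal U$.} By \eqref{eqn:weights} we have
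$|y-g|=|\eta|\le3CHq/(2k)$. To estimate $t=\p_qf$ above $I_j$, start the integral
at the left endpoint of $I_j$. The term involving $g$ contributes at most $C/N$.
During one turn around $O_j^\pm$, the total variation of $\theta$ is at most
$1/N$ and $|\p_q\eta|\le3CH/(2k_j^\pm)$. All turns around the two ovals thus
contribute at most $3CH/N$. We conclude that
$$
|y-g|\le\frac{3CH}{2k}\,q,\qquad |t|\le\frac{(1+3H)C}{N}.
$$
Fix $k$ and $N$ so large that the two constants are less than $\epsilon$.

\emph{The ends are as claimed.} Near both ends we have $g=0$ and $w_j^\pm=Cq$, so
$y=q\,p(u)$ and $f=q\,z(u)$ for functions with $z'=p\,\theta'$. By
\eqref{eqn:substitution}, $L$ is there the cylinder over the Legendrian knot with
front $u\mapsto(\theta(u),z(u))$. This front has two cusps for each turn. Between
consecutive passages over the same value of $\theta$, the function $z$ strictly
decreases in the case of $O_j^+$ and strictly increases in the case of $O_j^-$.
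Hence the front has no crossings, and it is obtained from that of the zero
section by inserting $\sum_jk_j^+$ zigzags of one sign and $\sum_jk_j^-$ of the
other. These two sums can be any integers that are at least $n=Nk$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Lagrangian}]
Lemma~\ref{lemma:totallyReal} gives a totally real concordance from some
$\Lambda_-^{a_0,b_0}$ to a stabilization of $\Lambda_+$. Apply
Lemma~\ref{lemma:model} to it, and take the images under $\Psi$ of the annuli in
Lemma~\ref{lemma:loops}. These are Lagrangian concordances from
$\Lambda_-^{a_0+a,\,b_0+b}$ to stabilizations of $\Lambda_+$, for all
sufficiently large $a$ and $b$.
\end{proof}

\section{Examples of Mazur type}
\label{sec:examples}

\subsection{Reversing a Legendrian surgery}

Let $(M,\xi)$ be a closed connected contact $3$-manifold, and let $V$ be the
Weinstein cobordism obtained by attaching one $1$-handle to it. The positive
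boundary of $V$ is $Y=M\#(S^1\times S^2)$. Let $S\subset Y$ be the belt sphere,
and fix a Legendrian knot $\Lambda_0\subset Y$ that meets $S$ transversely in one
point. For any Legendrian knot $\Lambda\subset Y$, write $W_\Lambda$ for the
Weinstein cobordism obtained from $V$ by attaching a $2$-handle along $\Lambda$,
and $M_\Lambda$ for its positive boundary. Up to Weinstein homotopy, these depend
only on the Legendrian isotopy class of $\Lambda$.

The first lemma is the light bulb theorem for concordance \cites{DNPR,Yildiz}.
Its proof is Norman's trick.

\begin{lemma}
\label{lemma:lightBulb}
Every knot $K\subset Y$ that is freely homotopic to $\Lambda_0$ is smoothly
concordant to $\Lambda_0$.
\end{lemma}

\begin{proof}
The trace of a generic homotopy is an immersed annulus $A\subset SY$ that is
cylindrical near both ends and has finitely many transverse double points
$x_1,\dots,x_m$. Choose distinct large numbers $q_i$. The spheres
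$S_i=\{q_i\}\times S$ are disjoint, and each meets $A$ transversely in a single
point $r_i$. In the domain of $A$, choose disjoint arcs that join one preimage of
$x_i$ to $r_i$ and avoid all other preimages of double points.

For each $i$, remove a small disk around $x_i$ from the other sheet of $A$, and a
small disk around $r_i$ from $S_i$. Join the two resulting circles by the
boundary of a thin normal disk bundle of $A$ over the $i$th arc. This removes the
double point and creates no new ones. It changes the domain by connected sum with
a sphere, so the final surface is an embedded annulus with the same ends.
\end{proof}

The next lemma is standard, cf.~\cite{EGL}.

\begin{lemma}
\label{lemma:disk}
Let $(X,d\lambda)$ be an exact cobordism that contains $V$ as its lowest part.
Let $D\subset X\setminus\operatorname{int}V$ be an embedded Lagrangian disk that
is disjoint from the positive boundary of $X$, meets $V$ exactly in a Legendrian
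knot $\Lambda=\p D$, and is tangent to the Liouville vector field near $\p D$.
Then there are a function $F$, vanishing on $V$ and near $\p X$, and a
neighborhood $W$ of $V\cup D$, such that $(W,\lambda+dF)$ is a copy of
$W_\Lambda$.
\end{lemma}

\begin{proof}
Let $\lambda'$ be the Liouville form of $W_\Lambda$, and let $D'$ be the core of
its $2$-handle. The Liouville flows extend the identity of $V$ to a neighborhood
of $V$, matching $D'$ with $D$ near their boundaries. By the relative Lagrangian
neighborhood theorem, this extends to a symplectomorphism $\psi$ from a regular
neighborhood of $V\cup D$ to one of $V\cup D'$. The form $\psi^*\lambda'-\lambda$
is closed and vanishes near $V$. Since $H^1(D,\p D;\RR)=0$, it equals $dF$ for a
function $F$ that vanishes near $V$. Take the handle so thin that $W_\Lambda$
lies in the image of $\psi$, put $W=\psi^{-1}(W_\Lambda)$, and cut off $F$
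outside $W$.
\end{proof}

\begin{prop}
\label{prop:reverse}
Let $\Lambda\subset Y$ be a Legendrian knot freely homotopic to $\Lambda_0$.
There is an integer $n$ such that the following hold whenever
$\Lambda'=\Lambda^{a,b}$ with $a,b\ge n$.
\begin{enumerate}
\item The cobordism $W_{\Lambda'}$ embeds symplectically into the symplectization
of $(M,\xi)$, by a map that is the identity near its negative boundary.
\item There is an exact cobordism $Z$ from $M_{\Lambda'}$ to $(M,\xi)$.
\item Both $W_{\Lambda'}$ and $Z$ are integral homology cobordisms.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma~\ref{lemma:lightBulb} and Proposition~\ref{prop:Lagrangian}, for all
large $a$ and $b$ there is a Lagrangian concordance $L\subset SY$ from $\Lambda'$
to a stabilization $\Lambda_0'$ of $\Lambda_0$. Stabilizations can be performed
away from $S$. After applying the lift to $SY$ of a contactomorphism that is
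contact isotopic to the identity, we may thus assume that $\Lambda_0'$ meets $S$
transversely in one point. This changes the negative end of $L$ only by a
Legendrian isotopy. After a dilation, $L$ is cylindrical outside
$(1,R)\times Y$ for some $R>1$.

Build a Weinstein cobordism $X$ by stacking $[1,R]\times Y$ on top of $V$ and
attaching a $2$-handle along $\{R\}\times\Lambda_0'$. Its attaching circle meets
the belt sphere of the $1$-handle transversely once. By the cancellation theorem
\cite[Theorem~12.22]{CE12}, $X$ is Weinstein homotopic to a cobordism without
critical points, through a homotopy that is fixed near the negative boundary.
Gray's theorem shows that the positive boundary of $X$ is contactomorphic to
$(M,\xi)$. Moser's argument for Liouville homotopies,
cf.~\cite[Proposition~11.8]{CE12}, embeds $X$ symplectically into the
symplectization of $(M,\xi)$ by a map that is the identity near the negative
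boundary.

The union of $L\cap([1,R]\times Y)$ with the core of the $2$-handle is an
embedded Lagrangian disk $D\subset X$ with boundary $\Lambda'\subset\p V$.
Lemma~\ref{lemma:disk} produces a copy $W\subset X$ of $W_{\Lambda'}$, which
proves (1). The region $Z=\overline{X\setminus W}$, with the primitive
$\lambda+dF$, proves (2).

Since $\Lambda'$ and $\Lambda_0'$ are both homotopic to $\Lambda_0$, the
inclusions of $M$ into $W$ and into $X$ are homotopy equivalences. Hence
$H_*(W,M)=0$, and $H_*(Z,M_{\Lambda'})\cong H_*(X,W)=0$ by excision.
Poincar\'e--Lefschetz duality gives the same vanishing relative to the other end
of each cobordism, which proves (3).
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:Mazur} and~\ref{thm:general}}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
By a theorem of Myers \cite{Myers}, every free homotopy class of loops in a
closed connected oriented $3$-manifold contains a knot whose complement is
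hyperbolic of finite volume. Choose such a knot in the class of $\Lambda_0$, and
a Legendrian representative $\Lambda$ of it. The manifolds $M_{\Lambda^{a,a}}$
are Dehn fillings of $Y\setminus\Lambda$ along pairwise distinct slopes, since
each stabilization lowers the contact framing by one.

By Thurston's Dehn surgery theorem \cite{Thurston}, all but finitely many of these
fillings are hyperbolic, and their volumes converge to that of $Y\setminus\Lambda$
while staying strictly below it. By Mostow rigidity they represent infinitely many
homeomorphism types. For large $a$, Proposition~\ref{prop:reverse} gives both
assertions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Mazur}]
Take $(M,\xi)=(S^3,\xi_\std)$, whose symplectization is
$(\RR^4\setminus\{0\},\omega_\std)$. Then $B^4\cup V=S^1\times B^3$. With a
suitable orientation, $K$ is freely homotopic to $\Lambda_0$. Let $\Lambda$ be a
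Legendrian representative of $K$, with contact framing $f_0$. The Weinstein domain
$B^4\cup W_{\Lambda^{a,b}}$ is diffeomorphic to $W(K,f_0-a-b-1)$. For $a,b\ge n$
it embeds symplectically into $\RR^4$ by Proposition~\ref{prop:reverse}(1), and
this covers all framings $f\le f_0-2n-1$.

The boundary of the image is of contact type, and it is an integral homology
sphere because $W(K,f)$ is contractible. Choosing $K$ with hyperbolic complement,
as in the previous proof, gives infinitely many hyperbolic examples.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hierarchy}]
For each $k\ge1$, Theorem~4 of \cite{LW} provides a closed connected contact
$3$-manifold $N_k$ with algebraic torsion of order $k$ but not $k-1$. Let
$(M_k,\xi_k)$ be one of the hyperbolic manifolds that Theorem~\ref{thm:general}
associates to $N_k$. By \cite[Theorem~1]{LW}, algebraic torsion of a given order
passes from the positive to the negative end of an exact cobordism. There are
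such cobordisms in both directions, so $M_k$ and $N_k$ have algebraic torsion of
the same orders.

An exact cobordism from $M_\ell$ to $M_k$ would yield one from $N_\ell$ to $N_k$.
For $\ell>k$ this is excluded by \cite[Corollary~1]{LW}, which Hutchings also
proves in the appendix of that paper without using Symplectic Field Theory.
\end{proof}

\section{Outlook}
\label{sec:outlook}

We have not determined which integral homology spheres are of contact type in
$\RR^4$. Two narrower problems seem worth isolating.

All of our examples bound contractible domains, whereas
Theorem~\ref{thm:acyclic} gives only acyclicity. The construction relies on a
sphere that meets the attaching circle once, and we do not see how to use it to
produce a nontrivial perfect fundamental group.

\begin{question}
Is every acyclic domain in $\RR^4$ with contact type boundary contractible?
\end{question}

The integer $n$ in Proposition~\ref{prop:reverse} comes from an approximation
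argument, and we have no control over it. It is natural to look for lower bounds
of the kind introduced in \cite{LW}.

\begin{question}
Can the minimal number of stabilizations in Proposition~\ref{prop:reverse} be
arbitrarily large? Is it bounded below by an order of torsion in some Floer
theory associated to $\Lambda$?
\end{question}

Finally, the two cobordisms in Theorem~\ref{thm:general} are inverse to each
other in one order only. They therefore do not decide whether contact
$3$-manifolds with symplectomorphic symplectizations must be contactomorphic; see
\cite{Iida} for recent progress on that problem.

\end{document}
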